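\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\uM}{\overline{\mathrm M}}
\newcommand{\lM}{\underline{\mathrm M}}

\begin{document}
\title{Equilibrium states defined by densities\\ beyond uniform hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Parmenter and Pollicott obtained the Gibbs measures of a hyperbolic attractor by putting densities on a piece of unstable manifold and averaging the push-forwards. We show that for $C^\infty$ diffeomorphisms this construction needs no hyperbolicity assumption. On surfaces we also find its speed. If the diffeomorphism is topologically mixing, the potential is H\"older and no equilibrium state has zero entropy, then suitable push-forwards converge exponentially fast, without averaging. In particular, when the topological entropy $h$ is positive, the $n$th iterate of any smooth arc has length $ce^{nh}$ up to an exponentially smaller error. The proof gives a spectral gap for a transfer operator which is constructed without cone fields or symbolic dynamics.
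\end{abstract}

\section{Introduction}

A classical way to find a natural invariant measure is to iterate a small piece of submanifold and follow its mass. For a hyperbolic attractor, the volume on an unstable disc leads to the Sinai--Ruelle--Bowen measure. Parmenter and Pollicott \cite{PP1} showed that the other Gibbs measures arise in the same way, once the volume is multiplied by a density depending on the number of iterates. In \cite[\S7]{PP1} they proposed extending the method to $C^\infty$ surface diffeomorphisms, and asked how fast it converges. In this article we remove the hyperbolicity hypothesis for $C^\infty$ diffeomorphisms in every dimension, and we determine the speed on surfaces.

\subsection{Equilibrium states for smooth diffeomorphisms}

Let $f$ be a diffeomorphism of a closed Riemannian manifold $M$, let $G:M\to\mathbb R$ be continuous, and write $S_nG=\sum_{j=0}^{n-1}G\circ f^j$. The pressure $P(G)$ is the supremum of $h(\mu)+\int G\,d\mu$ over invariant probability measures, and a measure attaining it is an \emph{equilibrium state}. For a compact embedded disc $W$ with induced volume $\lambda$, put
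\[
Z_n(W)=Z_n^G(W)=\int_W e^{S_nG(y)}\,|\det(Df^n|T_yW)|\,d\lambda(y),
\]
and define probability measures $\lambda_n$ and $\mu_n$ by
\begin{equation}\label{def}
\frac{d\lambda_n}{d\lambda}(y)=\frac{e^{S_nG(y)}\,|\det(Df^n|T_yW)|}{Z_n(W)},
\qquad
\mu_n=\frac1n\sum_{k=0}^{n-1}f^k_*\lambda_n .
\end{equation}

\begin{thm}[Parmenter--Pollicott \cite{PP1}]\label{thm:PP}
Let $X$ be a topologically mixing hyperbolic attractor of a $C^{1+\alpha}$ diffeomorphism, and let $W$ be a local unstable manifold in $X$. Every weak star accumulation point of $(\mu_n)$ is an equilibrium state of $f|X$ for $G$. If $G$ is H\"older, then $\mu_n$ converges to its Gibbs measure.
\end{thm}

This complements the construction of Climenhaga, Pesin and Zelerowicz \cite{CPZ}, which starts from a fixed, usually singular, measure. It has been extended to some partially hyperbolic attractors \cite{PP2} and to Smale spaces \cite{PP3}. Dong and Qiao \cite{DQ} extended it further, to systems with an expanding foliation, subexponential growth along a complementary foliation and a strong mixing property. For smooth maps, none of this structure is needed if one starts from a typical Pesin unstable manifold $W^u(x)$.

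\begin{thm}\label{thm:A}
Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold, let $G$ be continuous, and let $\mu$ be an ergodic equilibrium state for $G$ (one always exists). For $\mu$-almost every $x$ and every compact smooth disc $W$ which is a neighbourhood of $x$ in $W^u(x)$,
\[
\lim_{n\to\infty}\frac1n\log Z_n(W)=P(G),
\]
and every accumulation point of $(\mu_n)$ is an equilibrium state for $G$. In particular, $\mu_n\to\mu$ if the equilibrium state is unique.
\end{thm}

Zero Lyapunov exponents are allowed. For $G=0$ the growth rate is known from work of Yomdin \cite{Y}, Newhouse \cite{N1} and Cogswell \cite{C}, and our short proof is a weighted form of their arguments. Amroun \cite{A}, using a formula of Kozlovski \cite{Ko}, obtained equilibrium states of smooth maps from densities on the whole manifold.

\subsection{Speed of convergence for surface diffeomorphisms}

Our main result concerns surfaces. We consider two conditions.
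\begin{itemize}
\item[(H1)] Every equilibrium state for $G$ has positive entropy. Equivalently, $\max_\mu\int G\,d\mu<P(G)$.
\item[(H2)] There is only one equilibrium state $\mu_G$, and it is ergodic for every iterate of $f$.
\end{itemize}
For $G=0$, condition (H1) says that the topological entropy is positive. If $f$ is a topologically mixing $C^\infty$ surface diffeomorphism and $G$ is H\"older, then (H1) implies (H2), by a theorem of Buzzi, Crovisier and Sarig \cite[\S1.3]{BCS1}. We say that an arc \emph{crosses} a curve if they meet transversally at an interior point of the arc.

\begin{thm}\label{thm:B}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface and let $G$ be an $\alpha$-H\"older function satisfying {\rm(H1)}. There is $0<\theta<1$ such that the following hold for every compact smooth embedded arc $W$.
\begin{enumerate}
\item There are finitely many complex numbers $\omega$ of modulus one, independent of $W$, and polynomials $Q_{\omega,W}$, such that
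\[
e^{-nP(G)}Z_n(W)=\sum_\omega Q_{\omega,W}(n)\,\omega^n+O(\theta^n).
\]
\item If {\rm(H2)} also holds, then
\[
e^{-nP(G)}Z_n(W)=c(W)+O(\theta^n).
\]
There is a periodic saddle $p$, independent of $W$, such that $c(W)>0$ if and only if $W$ crosses $W^s(p)$. For $\mu_G$-almost every $x$ this is the case for every neighbourhood $W$ of $x$ in $W^u(x)$.
\item If {\rm(H2)} holds and $c(W)>0$, there is $C>0$ such that for all $\alpha$-H\"older $F$ and all $0\le k\le n$,
\begin{equation}\label{rate}
\Big|\int F\,d(f^k_*\lambda_n)-\int F\,d\mu_G\Big|\le C\|F\|_\alpha\,(\theta^k+\theta^{n-k}).
\end{equation}
Moreover, there is a linear functional $B_W$ such that
\[
\int F\,d\mu_n=\int F\,d\mu_G+\frac{B_W(F)}n+O(\theta^n).
\]
\end{enumerate}
\end{thm}

Whether the averaging in \eqref{def} is necessary was asked in \cite{PP3}. In the present setting it is not, and it slows the convergence down. The single measure $f_*^{\lfloor n/2\rfloor}\lambda_n$ converges exponentially fast, whereas the order $1/n$ for $\mu_n$ cannot be improved (Remark \ref{rem:sharp}).

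The closest earlier results are of two kinds. Zang \cite{Z} identified the exponential growth rate of the length of curves, also in finite smoothness. Such results determine $Z_n(W)$ only up to a factor $e^{o(n)}$. On the other hand, symbolic dynamics has given exponential mixing for the measure of maximal entropy \cite{BCS3} and for a class of equilibrium states \cite{LuY}, invariant families of leaf measures \cite{BO}, and a prime orbit theorem \cite{LT}. These concern the hyperbolic orbits which the coding sees. The integral $Z_n(W)$ involves every point of $W$, including those near tangencies, and we must show that the non-hyperbolic part is exponentially smaller than the rest.

We do this by letting a transfer operator act on functionals of curves, as Gou\"ezel and Liverani \cite{GL} do for hyperbolic sets. Our norms are modelled on those of Demers and Liverani \cite{DL}, and the counting of long and short curves is familiar from billiards \cite{BD}. Here, however, curves in all directions are admitted. They are subdivided by Yomdin's method, using Burguet's notion of bounded curve \cite{Bu}. The principle that stretches of orbit without expansion carry no entropy comes from \cite{BCS2,Bu}; we prove an elementary quantitative form of it.

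Examples are given in \S2. Theorem \ref{thm:A} is proved in \S3 and Theorem \ref{thm:B} in \S\S4--5. In \S6 we describe what remains open.

\section{Measures of maximal entropy and other examples}

When $G=0$, the number $Z_n(W)$ is the length of $f^nW$. Theorem \ref{thm:B} then gives the following.

\begin{cor}
Let $f$ be a topologically mixing $C^\infty$ diffeomorphism of a closed surface, with topological entropy $h>0$. There is $0<\theta<1$ such that every compact smooth arc satisfies
\[
\operatorname{length}(f^nW)=c(W)e^{nh}+O(\theta^ne^{nh}).
\]
The constant $c(W)$ is positive exactly when $W$ crosses the stable manifold of a certain fixed periodic orbit.
\end{cor}

The proof shows that $c(W)$ is continuous, and the error locally uniform, in the $C^\infty$ topology. Applying Fubini's theorem in charts, we deduce that $e^{-nh}\int_M\|Df^n\|\,dx$ is bounded away from $0$ and $\infty$. For these maps, this answers Zang's question \cite[\S1.3]{Z} about the rate of convergence in the integral formula for entropy.

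\begin{example}[Hyperbolic attractors]
Let $X$ be an infinite mixing hyperbolic attractor of a $C^\infty$ surface diffeomorphism, and let $G$ be H\"older on $X$. An ergodic measure not carried by $X$ gives no mass to a trapping neighbourhood $U$. If we extend $G$ so that it is very negative outside $U$, the Gibbs measure on $X$ is therefore the only equilibrium state, and (H1) and (H2) hold. The saddle $p$ lies in $X$, so every local unstable manifold in $X$ crosses $W^s(p)$. Thus \eqref{rate} holds for all the arcs in Theorem \ref{thm:PP}.
\end{example}

\begin{example}[Zero entropy]
For $f(x,y)=(x+y,y)$ on $\mathbb T^2$, the length of a vertical arc is multiplied by $\sqrt{1+n^2}$ after $n$ steps. This is not of the form in part 1 of Theorem \ref{thm:B}, so (H1) cannot be omitted.
\end{example}

\begin{example}[Higher dimensions]\label{ex:high}
Let $f$ be the product of a hyperbolic automorphism of $\mathbb T^2$ and the time-one map of the horocycle flow of a closed hyperbolic surface. The second factor is mixing, uniquely ergodic and of zero entropy. So $f$ has a unique measure of maximal entropy, the product of the two volumes, and $G=0$ satisfies (H1) and (H2). But unstable manifolds lie in the tori $\mathbb T^2\times\{z\}$, and each $f^k_*\lambda_n$ projects to a point mass on the second factor. Hence \eqref{rate} fails in higher dimensions.
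\end{example}

\section{Proof of Theorem \ref{thm:A}}

In this section $f$ is $C^\infty$ and $M$ has any dimension. We write $B(x,n,\epsilon)$ for the set of $y$ such that $f^jy$ is within $\epsilon$ of $f^jx$ for $0\le j\le n$. Separated sets are understood for the same range of times.

\subsection{Results from smooth ergodic theory}

\begin{lemma}[Yomdin \cite{Y}, see also \cite{Gr}]\label{lem:Y}
For every compact smooth disc $W$ and every $\eta>0$ there are $\epsilon,C>0$ such that $f^n(W\cap B(x,n,\epsilon))$ has volume at most $Ce^{\eta n}$ for all $x$ and $n$.
\end{lemma}

Newhouse \cite{N2} deduced that $h(\mu)$ is upper semicontinuous. Hence ergodic equilibrium states exist, and by \cite[Theorem 9.12]{W} every invariant $\mu$ satisfies
\begin{equation}\label{dual}
h(\mu)=\inf\Big\{P(F)-\int F\,d\mu: F\in C(M)\Big\}.
\end{equation}

Let $\mu$ be ergodic, with $k\ge1$ positive Lyapunov exponents. For almost every $y$, the set $W^u(y)$ of points whose backward orbits approach that of $y$ exponentially fast is a smooth immersed $k$-manifold \cite{BP}. Denote its metric by $d^u$, its balls by $B^u(y,s)$ and its Bowen balls by $B^u(y,n,s)$.

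\begin{lemma}\label{lem:LY}
\begin{enumerate}
\item {\rm(Pesin theory \cite{BP}.)} For each $\eta>0$ there is a measurable function $l\ge1$ with $l\circ f\le e^\eta l$ such that, for almost every $y$ and all $s\le1/l(y)$, the ball $B^u(y,s)$ has volume at least $s^k/l(y)$, and $f^{-j}B^u(y,s)\subset B^u(f^{-j}y,l(y)s)$ for all $j\ge0$.
\item {\rm(Ledrappier--Young \cite[\S7.2]{LY}.)} If $\mu_y$ are the conditional measures of $\mu$ for a measurable partition subordinate to the unstable manifolds, then almost everywhere
\[
\lim_{s\to0}\liminf_{n\to\infty}-\frac1n\log\mu_y(B^u(y,n,s))=h(\mu).
\]
\end{enumerate}
\end{lemma}

\subsection{Pressure and growth}

\begin{proposition}\label{prop:growth}
Every compact smooth disc satisfies $\limsup\frac1n\log Z_n(W)\le P(G)$. If $\mu$ is ergodic, then for $\mu$-almost every $x$ and every neighbourhood $W$ of $x$ in $W^u(x)$ we have $\liminf\frac1n\log Z_n(W)\ge h(\mu)+\int G\,d\mu$.
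\end{proposition}

\begin{proof}
Fix $\eta>0$. Take $\epsilon$ as in Lemma \ref{lem:Y}, so small that $G$ varies by at most $\eta$ on $\epsilon$-balls. The Bowen balls centred on a maximal $(n,\epsilon)$-separated set $\Sigma$ cover $M$. Hence $Z_n(W)\le Ce^{2\eta n}\sum_{x\in\Sigma}e^{S_nG(x)}$, which gives the upper bound.

If $\mu$ has no positive exponent, then $h(\mu)=0$ and $W=\{x\}$, and the lower bound is Birkhoff's theorem. Otherwise, for almost every $x$, each neighbourhood $W$ has positive $\mu_x$-measure. We can then choose a small $s_0>0$, a constant $l_0$ and a set $A\subset W$ with $\mu_x(A)>0$, such that $G$ varies by at most $\eta$ on $s_0$-balls and, for all $y\in A$ and all large $n$,
\[
B^u(y,s_0)\subset W,\quad l(y)\le l_0,\quad \mu_x(B^u(y,n,s_0))\le e^{-n(h(\mu)-\eta)},\quad \tfrac1nS_nG(y)\ge\int G\,d\mu-\eta .
\]
A maximal subset $\Sigma$ of $A$ which is $(n,s_0)$-separated for $d^u$ has at least $\mu_x(A)e^{n(h(\mu)-\eta)}$ elements. Put $s=s_0/(2l_0e^{\eta n})$. For $y\in\Sigma$ the sets $f^{-n}B^u(f^ny,s)$ lie in the disjoint sets $B^u(y,n,s_0/2)\subset W$. Therefore
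\[
Z_n(W)\ge\mu_x(A)\,e^{n(h(\mu)-\eta)}\,\frac{s^k}{l_0e^{\eta n}}\,e^{n(\int G\,d\mu-2\eta)}.
\]
Since $\eta$ is arbitrary, the lower bound follows.
\end{proof}

\begin{lemma}\label{lem:jensen}
Let $W$ be a $C^1$ disc. Suppose that for each Lipschitz $F$ and all small $t>0$ we have $\limsup\frac1n\log Z_n^{G+tF}(W)\le P(G+tF)$. If $\frac1n\log Z^G_n(W)\to P(G)$ and $\mu_n\to\nu$ along a subsequence, then $\nu$ is an equilibrium state for $G$.
\end{lemma}

\begin{proof}
The measure $\nu$ is invariant, since $\|f_*\mu_n-\mu_n\|\le2/n$. By Jensen's inequality,
\[
\frac{Z_n^{G+tF}(W)}{Z_n^G(W)}=\int e^{tS_nF}\,d\lambda_n\ge\exp\Big(tn\int F\,d\mu_n\Big).
\]
Thus $P(G+tF)\ge P(G)+t\int F\,d\nu$ for small $t>0$. By convexity this holds for $t=1$, and by density for all continuous $F$. Now \eqref{dual} gives $h(\nu)\ge P(G)-\int G\,d\nu$.
\end{proof}

Theorem \ref{thm:A} follows from Proposition \ref{prop:growth} and Lemma \ref{lem:jensen}.

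\section{Preliminaries for Theorem \ref{thm:B}}

From now on $M$ is a surface, $G$ is $\alpha$-H\"older with $\alpha\le1$, and (H1) holds. Subtracting a constant, we assume that $P(G)=0$. By (H1) there is $0<\gamma\le1$ such that
\begin{equation}\label{gap}
S_nG\le C-\gamma n\qquad(n\ge0).
\end{equation}
We embed $M$ isometrically in a Euclidean space and use the Euclidean distance. Let $e^\Lambda$, with $\Lambda\ge1$, be a Lipschitz constant for $f$ and $f^{-1}$, and put $\chi=\gamma/50$. Constants written $C$ or $c$ are positive and independent of $n$ and of the bounded curves defined below. Constants written $C_n$ may depend on $n$.

The remaining parameters come from an elementary fact.

\begin{lemma}\label{lem:real}
There is $0<\delta_0\le1$, depending only on $\chi$ and $\Lambda$, with the following property. Let $a,b:[0,1]\to\mathbb R$ be $\Lambda$-Lipschitz, and suppose that for some $s\le t$
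\[
a(t)-a(s)\le\chi(t-s)-\chi/10\qquad\text{or}\qquad b(t)-b(s)\ge-\chi(t-s)+\chi/10 .
\]
Then there is a closed interval $J$ with $|J|\ge\delta_0$ such that either
\begin{itemize}
\item[\rm(i)] $a(t)-a(s)<2\chi|J|$ for all $s\le t$ in $J$, or
\item[\rm(ii)] $a(t)-a(s)>-2\chi|J|$ and $b(t)-b(s)>-2\chi|J|$ for all $s\le t$ in $J$.
\end{itemize}
\end{lemma}

\begin{proof}
There is an interior point at which both functions are differentiable and $a'<\chi$ or $b'>-\chi$. A short interval about this point satisfies (i) if $a'<\chi$, and (ii) otherwise. The same interval works for all uniformly nearby pairs. The pairs satisfying the hypothesis with $a(0)=b(0)=0$ form a compact set, so finitely many intervals suffice.
\end{proof}

We fix
\[
\kappa=\frac{\gamma\delta_0}{10},\qquad \beta=\min\Big\{\frac\alpha4,\frac{\kappa}{20\Lambda}\Big\},\qquad \eta=\frac{\beta\chi}{10},\qquad \rho=\frac{\gamma}{2\Lambda}.
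\]

\subsection{Subdividing curves}

The next definition depends on $r\ge3$ and $\epsilon>0$, which will be chosen in Lemma \ref{lem:sub}. By an \emph{arc} we mean a $C^{r-1,1}$ embedding of $[0,1]$ in $M$ with nonvanishing derivative. Restrictions to subintervals are always reparametrized affinely.

\begin{definition}
An arc $\sigma$ is \emph{straight} if $\|\sigma^{(j)}\|_\infty\le\frac1{10}\min|\sigma'|$ for $2\le j\le r$. It is a \emph{bounded curve} if in addition $|\sigma'|\le\epsilon$.
\end{definition}

Both properties pass to restrictions, and every arc can be cut into finitely many bounded curves. A straight arc satisfies
\begin{equation}\label{chord}
\max|\sigma'|\le1.1\min|\sigma'|,\qquad |\sigma(t)-\sigma(s)|\ge0.85\,|t-s|\max|\sigma'| .
\end{equation}

\begin{lemma}\label{lem:sub}
There are integers $r,q,K$ with $8K\le e^{\eta q}$ such that the following holds for all small $\epsilon$. For every bounded curve $\sigma$, the interval $[0,1]$ can be cut into at most $K$ intervals on each of which $f^q\sigma$ is straight. The same is true of $f^{-q}\sigma$.
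\end{lemma}

\begin{proof}
Let $r$ and $q$ be arbitrary for the moment. Put $s=\min|\sigma'|$ and $\Gamma=f^q\sigma$. Extend $f^q$ to a neighbourhood of $M$ using the nearest point projection. The chain rule gives $\Gamma^{(r)}=Df^q\sigma^{(r)}+O_{q,r}(s^2)$. So for small $\epsilon$,
\[
\|\Gamma^{(r)}\|_\infty\le e^{q\Lambda}s,\qquad e^{-q\Lambda}s\le|\Gamma'|\le1.1e^{q\Lambda}s .
\]
Cut $[0,1]$ into $\lceil(100e^{2q\Lambda})^{1/(r-1)}\rceil$ equal intervals $J$. On each of them write $\Gamma'=Q+R$, where $Q$ is a Taylor polynomial of degree $r-2$. Then
\[
|J|^j|R^{(j)}|\le e^{q\Lambda}s|J|^{r-1}\le\tfrac1{100}\min|\Gamma'|\qquad(0\le j\le r-1).
\]
In particular $|Q|^2$ varies by a factor at most $2e^{4q\Lambda}$ on $J$. Unless $|Q|^2$ is constant, cut $J$ at the $O(rq\Lambda)$ points where it equals an integer power of $2$. On each resulting interval $J'$ we have $\max|Q|\le\sqrt2\min|Q|$. Markov's inequality for polynomials then gives $|J'|^j|Q^{(j)}|\le C(r)\min_{J'}|Q|$. After cutting $J'$ into a number of equal parts $J''$ depending only on $r$, we get
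\[
|J''|^j\,|\Gamma^{(j+1)}|\le\tfrac1{10}\min_{J''}|\Gamma'|\qquad(1\le j\le r-1),
\]
which says that $\Gamma|J''$ is straight. We have used at most $C(r)q\Lambda e^{2q\Lambda/(r-1)}$ intervals. Choose $r$ with $2\Lambda/(r-1)<\eta/2$, and then $q$ large.
\end{proof}

We fix these integers. We take $\epsilon$ so small that, in addition, $G$ and $G\circ f^{-1}$ vary by at most $\eta$ on balls of radius $2\epsilon e^{q\Lambda}$.

For each bounded curve $\sigma$ fix a subdivision as in the lemma, and cut each straight piece $\Gamma$ of $f^q\sigma$ into $\lceil\max|\Gamma'|/\epsilon\rceil$ equal parts. These parts are bounded curves, which we call the \emph{children} of $\sigma$. A child is \emph{long} if it is neither the first nor the last part of its piece $\Gamma$. Long children have speed at least $\epsilon/2$. There are at most $e^{q\Lambda}+K\le2e^{q\Lambda}$ children, and at most $2K$ of them are not long. By \eqref{chord}, at most $7K$ children meet a given ball of radius $\epsilon$.

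Iterating, we obtain for each $n\in q\mathbb N$ a partition $\cI_n(\sigma)$ of $[0,1]$ into intervals $I$ for which $\sigma_I=f^n\sigma|I$ is a bounded curve. Times indexing these partitions are always multiples of $q$. The \emph{ancestors} of $I$ are the intervals containing it at times $q,2q,\dots,n$, and we call an interval long if its curve is a long child. Induction gives
\begin{equation}\label{bowen}
\#\{I\in\cI_n(\sigma):\sigma(I)\cap B(x,n,\epsilon)\ne\emptyset\}\le(7K)^{n/q}\le e^{\eta n}.
\end{equation}
We put
\[
w_I=\max_Ie^{S_nG\circ\sigma},\qquad \underline w_I=\min_Ie^{S_nG\circ\sigma},\qquad T_n(\sigma)=\sum_{I\in\cI_n(\sigma)}w_I .
\]

\subsection{Most of the weight is hyperbolic}

For a unit tangent vector $v$, let
\[
a_j(v)=\log|Df^jv|,\qquad b_j(v)=\log|\det Df^j|-a_j(v).
\]
Thus $Df^j$ multiplies distances to the line through $v$ by $e^{b_j(v)}$.

\begin{definition}
An interval $I\in\cI_n(\sigma)$ is \emph{good} if
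\begin{itemize}
\item[(G1)] at least $\rho n/q$ of its ancestors are long, and
\item[(G2)] for each unit tangent vector $v$ of $\sigma|I$ and all integers $0\le i\le j\le n$,
\[
a_j(v)-a_i(v)\ge\chi(j-i)-\chi n/10,\qquad b_j(v)-b_i(v)\le-\chi(j-i)+\chi n/10 .
\]
\end{itemize}
Otherwise it is \emph{bad}.
\end{definition}

\begin{proposition}\label{prop:count}
For all bounded curves $\sigma$ and all $n\in q\mathbb N$,
\[
T_n(\sigma)\le Ce^{3\eta n}\qquad\text{and}\qquad\sum_{I\in\cI_n(\sigma)\text{ bad}}w_I\le Ce^{-\kappa n}.
\]
\end{proposition}

\begin{proof}
Let $\Sigma\subset M$ be a maximal $(n,\epsilon)$-separated set. As $P(G)=0$, we have $\sum_{x\in\Sigma}e^{S_nG(x)}\le Ce^{\eta n}$. Each $\sigma(I)$ meets $B(x,n,\epsilon)$ for some $x\in\Sigma$, and then $w_I\le e^{S_nG(x)+\eta n}$ by the choice of $\epsilon$. The first bound now follows from \eqref{bowen}.

The number of intervals failing (G1) is at most
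\[
2^{n/q}(2K)^{n/q}(2e^{q\Lambda})^{\rho n/q}\le e^{\eta n+\gamma n/2}.
\]
By \eqref{gap} their total weight is at most $Ce^{-\kappa n}$.

Suppose that (G2) fails for some $v$, and that $n$ is large. Apply Lemma \ref{lem:real} to the piecewise linear functions with $a(j/n)=a_j(v)/n$ and $b(j/n)=b_j(v)/n$. Shrink $nJ$ to an interval $[i,i+m]$ with $i,m\in q\mathbb Z$ and $m\ge\frac23n|J|\ge\frac23\delta_0n$. The unit vector $u$ in the direction of $Df^iv$ then satisfies one of
\begin{itemize}
\item[(i)] $a_j(u)\le3\chi m$ for $0\le j\le m$;
\item[(ii)] $a_k(u)-a_j(u)\ge-3\chi m$ and $b_k(u)-b_j(u)\ge-3\chi m$ for $0\le j\le k\le m$.
\end{itemize}
We claim that for any bounded curve $\tau$, at most $Ce^{\gamma m/2+\eta m}$ elements of $\cI_m(\tau)$ carry such a tangent vector $u$.

Consider (i). A long interval of $\cI_j(\tau)$, $j\le m$, which carries such a vector has length at least $e^{-3\chi m}/2$, because its curve has speed at least $\epsilon/2$. So there are at most $2e^{3\chi m}$ of them for each $j$. An element of $\cI_m(\tau)$ is determined by its last long ancestor, if there is one, and by a sequence of children which are not long. This leaves at most $(1+2me^{3\chi m})(2K)^{m/q}$ possibilities.

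Consider (ii), and let $x$ be the base point of $u$. In orthonormal frames whose first vectors are parallel to $Df^ju$, the derivatives along the orbit are triangular. Multiplying out their inverses gives
\[
\|(Df^{k-j}(f^jx))^{-1}\|\le A:=Cme^{6\chi m}\qquad(0\le j\le k\le m).
\]
For a point $y$, let $e_j$ be the distance between $f^jx$ and $f^jy$. Write the backward orbit of $f^my$ in exponential charts along that of $f^mx$. As long as the distances remain small, variation of constants gives
\[
e_j\le CAe_m+CA\sum_{k=j+1}^me_k^2 .
\]
If $e_m\le s:=c/(mA^2)$ with $c$ small, backward induction yields $e_j\le2CAs\le\epsilon$ for all $j$, so $y\in B(x,m,\epsilon)$. Now choose a maximal $s$-separated subset of the points $f^mx$ arising from (ii). It has $O(s^{-2})=O(m^6e^{24\chi m})$ elements. Since $24\chi<\gamma/2$, the base points are covered by $Ce^{\gamma m/2}$ Bowen balls. By \eqref{bowen}, the claim follows.

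Finally, split each orbit at the times $i$ and $i+m$. Use the first bound on the two outer parts, and the claim together with \eqref{gap} on the middle part. Summing over $i$ and $m$, the intervals failing (G2) have total weight at most $Cn^2e^{3\eta n-\gamma\delta_0n/3}\le Ce^{-\kappa n}$.
\end{proof}

\subsection{A Banach space of functionals on curves}

For a real function $u$ on a subset of $M$, let $\|u\|_s$ be the larger of $\sup|u|$ and its $s$-H\"older constant. Such a function extends to the whole Euclidean space with the same norm.

A \emph{line density} is a continuous function $\varphi:TM\to\mathbb C$ with $\varphi(tv)=|t|\varphi(v)$ for real $t$. The basic example is $\one(v)=|v|$. For an arc $\sigma$ we write
\[
\varphi(\sigma,u)=\int_0^1u(\sigma(t))\,\varphi(\sigma'(t))\,dt,\qquad\varphi(\sigma)=\varphi(\sigma,1).
\]
Define the transfer operator by $L\varphi(v)=e^{G(x)}\varphi(Df\,v)$ for $v\in T_xM$. Then
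\begin{equation}\label{Ln}
L^n\varphi(\sigma,u)=\varphi\big(f^n\sigma,(ue^{S_nG})\circ f^{-n}\big),\qquad L^n\one(\sigma)=Z_n(\sigma).
\end{equation}
Two arcs are \emph{$\delta$-close} if $|\sigma_1-\sigma_2\circ\xi|\le\delta$ for some increasing homeomorphism $\xi$ of $[0,1]$. With all curves bounded, put
\begin{align*}
|\varphi|&=\sup\{|\varphi(\sigma,u)|:\|u\|_{4\beta}\le1\},\\
\|\varphi\|'&=\sup\{|\varphi(\sigma,u)|:\|u\|_{2\beta}\le1\},\\
\|\varphi\|''&=\sup\{\delta^{-\beta}|\varphi(\sigma_1,u)-\varphi(\sigma_2,u)|:\delta>0,\ \sigma_1,\sigma_2\text{ $\delta$-close},\ \|u\|_{4\beta}\le1\},
\end{align*}
and $\|\varphi\|=\|\varphi\|'+\|\varphi\|''$. Let $\cD$ be the space of line densities of finite norm, and let $\cB$ be its completion.

By continuity, $\varphi(\sigma,u)$ is defined for all $\varphi\in\cB$, all arcs $\sigma$ and all $2\beta$-H\"older $u$. It is additive when $\sigma$ is cut, and it depends only on the values of $u$ on $\sigma$. The norms are given by the same formulae on $\cB$, so these numbers determine $\varphi$. We write $\varphi\ge0$ if $\varphi(\sigma,u)\ge0$ whenever $u\ge0$.

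\begin{lemma}\label{lem:B}
\begin{enumerate}
\item $\one\in\cD$.
\item $L$ is bounded on $\cB$, and multiplication by a function $F$ has norm at most $C\|F\|_{4\beta}$.
\item If arcs $\sigma_i$ converge to an arc $\sigma$ in $C^1$ and are bounded in $C^{r-1,1}$, then $\varphi(\sigma_i,u)\to\varphi(\sigma,u)$ for $\varphi\in\cB$ and $4\beta$-H\"older $u$. Every arc is such a limit of smooth arcs.
\item The unit ball of $\cB$ is totally bounded for $|\cdot|$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $\sigma_1,\sigma_2$ be $\delta$-close with $\delta\le1$. Cut $\sigma_1$ into $\lceil\delta^{-1/2}\rceil$ equal parts, and cut $\sigma_2$ correspondingly. By \eqref{chord} all pieces have length $O(\delta^{1/2})$. A piece of length $l$, on a parameter interval of length $s$, exceeds its chord by at most $sl$. So replacing all pieces by chords costs $O(\delta^{1/2})$. Corresponding chords differ in length by at most $2\delta$, and $u$ varies by $O(\delta^{2\beta})$ on corresponding pieces. Hence $\one(\sigma_1,u)-\one(\sigma_2,u)=O(\delta^{2\beta})$.

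2. By the chain rule there is $N$ such that cutting $f\sigma$ into $N$ equal parts gives bounded curves, for every bounded curve $\sigma$. For two $\delta$-close curves, the common refinement gives at most $2N$ pairs which are $e^\Lambda\delta$-close. Now use \eqref{Ln}. The second assertion is immediate.

3. Cut all the arcs into the same large number of equal parts and use $\|\cdot\|''$. For the approximation, mollify and project to $M$.

4. The pairs $(\sigma,u)$ with $\|u\|_{4\beta}\le1$ form a totally bounded set for the uniform distance on $\sigma$ and the norm $\|\cdot\|_{2\beta}$ on $u$. The unit ball is bounded and uniformly equicontinuous on this set.
\end{proof}

\subsection{Quasi-compactness}

We first match the images of two very close curves. Let $v_i(t)$ be the unit tangent vector of $\sigma_i$ at $t$.

\begin{lemma}\label{lem:match}
Fix $n$. If $\delta$ is small enough and $\sigma_1,\sigma_2$ are $\delta$-close bounded curves, there are an increasing homeomorphism $\xi$ of $[0,1]$ and a possibly empty interval $J_0$ such that:
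\begin{enumerate}
\item $|f^n\sigma_1(t)-f^n\sigma_2(\xi t)|\le3e^{n\Lambda}\delta$ for all $t$;
\item $|f^n\sigma_1(t)-f^n\sigma_2(\xi t)|\le2\delta\min\{e^{b_n(v_1(t))},e^{b_n(v_2(\xi t))}\}$ for $t\in J_0$;
\item the points $\sigma_1(t)$ and $\sigma_2(\xi t)$ with $t\notin J_0$ are covered by two Bowen balls $B(\cdot,n,\epsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_0$ be the given matching and put $\zeta=\epsilon e^{-n\Lambda}/10$. If $\sigma_1$ has length at most $3\zeta$, take $\xi=\xi_0$ and $J_0=\emptyset$. Otherwise let $J_0$ consist of the parameters at arc length at least $\zeta$ from both ends of $\sigma_1$.

The estimates below are uniform in the curves as $\delta\to0$, with $n$ fixed. The arcs $\sigma_i$ and $\Gamma_i=f^n\sigma_i$ have bounded second derivatives and speeds bounded below. Comparing chords of length about $\sqrt\delta$ shows that $v_1(t)-v_2(\xi_0t)=o(1)$. The same is then true of the unit tangents of $\Gamma_1$ and $\Gamma_2$. For $t\in J_0$ let $\xi t$ be the solution $s$ near $\xi_0t$ of
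\[
\langle\Gamma_2(s)-\Gamma_1(t),\Gamma_1'(t)\rangle=0 .
\]
Near this point the left side has positive $s$-derivative and negative $t$-derivative, both bounded away from zero. So $\xi$ is well defined, continuous and increasing on $J_0$. The arc of $\Gamma_2$ between $\xi_0t$ and $\xi t$ has length at most $2e^{n\Lambda}\delta$.

By Taylor's formula, the component of $\Gamma_2(\xi_0t)-\Gamma_1(t)$ orthogonal to $\Gamma_1'(t)$ has length at most $e^{b_n(v_1(t))}\delta+O(\delta^2)$. Moving from $\xi_0t$ to $\xi t$ removes the tangential component and changes the orthogonal one by $o(\delta)$. As $v_2(\xi t)=v_1(t)+o(1)$, this proves 2.

On each of the two end intervals, let $\xi$ be $\xi_0$ followed by the linear rescaling of arc length along $\Gamma_2$ which makes $\xi$ continuous. This moves points by at most $2e^{n\Lambda}\delta$, so 1 holds. The choice of $\zeta$ gives 3.
\end{proof}

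\begin{proposition}\label{prop:qc}
The essential spectral radius of $L$ on $\cB$ is less than $1$.
\end{proposition}

\begin{proof}
We shall show that for $n\in q\mathbb N$,
\begin{equation}\label{LY}
\|L^n\varphi\|\le Cne^{-\beta\chi n/5}\|\varphi\|+C_n|\varphi| .
\end{equation}
By Lemma \ref{lem:B}, for a large $n$ the image of the unit ball under $L^n$ is then covered by finitely many sets of diameter less than $1/2$. The proposition follows from Nussbaum's formula \cite{Nu}, as in Hennion's theorem.

Note first that $|L^n\varphi|\le C_n|\varphi|$, by \eqref{Ln}. Also, for $I\in\cI_n(\sigma)$ and $0\le j\le n$, (G2) and \eqref{chord} give
\begin{equation}\label{lip}
\operatorname{Lip}(f^{-j}|\sigma_I)\le
\begin{cases}2e^{\chi n/10-\chi j}&\text{if $I$ is good,}\\ e^{n\Lambda}&\text{in all cases.}\end{cases}
\end{equation}

\emph{The norm $\|\cdot\|'$.} Let $\|u\|_{2\beta}\le1$ and $s>0$. By mollifying, write $u=u_1+u_2$, where $\|u_1\|_{4\beta}\le C(s)$, $\sup|u_2|\le s$ and $\|u_2\|_{2\beta}\le2$. The contribution of $u_1$ is at most $C(s)C_n|\varphi|$. On $\sigma_I$, the function $(u_2e^{S_nG})\circ f^{-n}$ has $2\beta$-norm at most $2w_I\operatorname{Lip}(f^{-n}|\sigma_I)^{2\beta}+C_ns$. By \eqref{lip} and Proposition \ref{prop:count},
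\[
|L^n\varphi(\sigma,u_2)|\le\big(Ce^{3\eta n-1.8\beta\chi n}+Ce^{-\kappa n+2\beta\Lambda n}+C_ns\big)\|\varphi\| .
\]
Taking $s$ small in terms of $n$ gives a bound of the form \eqref{LY}.

\emph{The norm $\|\cdot\|''$.} Let $\sigma_1,\sigma_2$ be $\delta$-close and let $\|u\|_{4\beta}\le1$. We may assume that $\delta$ is as small as we wish in terms of $n$, since larger $\delta$ contribute at most $C_n|\varphi|$. Take $\xi$ and $J_0$ from Lemma \ref{lem:match}. Cut $[0,1]$ at the endpoints of $\cI_n(\sigma_1)$, of $\xi^{-1}\cI_n(\sigma_2)$ and of $J_0$. Each resulting interval $J$ satisfies $J\subset I_1$ and $\xi J\subset I_2$ for some $I_i\in\cI_n(\sigma_i)$. Call $J$ good if $J\subset J_0$ and at least one of $I_1,I_2$ is good, and bad otherwise. Let $w_J$ be the maximum of $e^{S_nG}$ on $\sigma_1(J)\cup\sigma_2(\xi J)$. For small $\delta$ we have $w_J\le2\min\{w_{I_1},w_{I_2}\}$.

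With at most two exceptions, $J$ has the same left endpoint as $I_1$ or $\xi^{-1}I_2$. We assign it to that interval, and no interval is used twice. By \eqref{bowen}, at most $Ce^{\eta n}$ of the intervals $J$ lie outside $J_0$. Proposition \ref{prop:count} and \eqref{gap} therefore give
\begin{equation}\label{sums}
\sum_Jw_J\le Ce^{3\eta n},\qquad\sum_{J\text{ bad}}w_J\le Ce^{-\kappa n}.
\end{equation}

Fix $J$ and consider the bounded curves $\Gamma_1=f^n\sigma_1|J$ and $\Gamma_2=f^n\sigma_2|\xi J$. If $J$ is good, we may suppose by symmetry that $I_1$ is good. Put $U=(ue^{S_nG})\circ f^{-n}$, and let $\widetilde U$ be an extension of $U|\Gamma_1$ with the same $4\beta$-norm. By \eqref{lip} and Lemma \ref{lem:match}, the curves $\Gamma_1,\Gamma_2$ are $\delta_J$-close, where
\[
\begin{array}{lll}
\|\widetilde U\|_{4\beta}\le Cn\,w_Je^{0.4\beta\chi n},\quad&\delta_J=2e^{-0.9\chi n}\delta\quad&\text{if $J$ is good,}\\[3pt]
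\|\widetilde U\|_{4\beta}\le Cn\,w_Je^{4\beta\Lambda n},&\delta_J=3e^{n\Lambda}\delta&\text{if $J$ is bad.}
\end{array}
\]
The function $\widetilde U-U$ vanishes on $\Gamma_1$ and has $4\beta$-norm at most $C_n$. On $\Gamma_2$ it is therefore at most $C_n\delta^{4\beta}$ in modulus, and by interpolation its $2\beta$-norm there is at most $C_n\delta^{2\beta}$. Hence
\begin{align*}
|\varphi(\Gamma_1,U)-\varphi(\Gamma_2,U)|&\le|\varphi(\Gamma_1,\widetilde U)-\varphi(\Gamma_2,\widetilde U)|+|\varphi(\Gamma_2,\widetilde U-U)|\\
&\le\big(\delta_J^\beta\|\widetilde U\|_{4\beta}+C_n\delta^{2\beta}\big)\|\varphi\| .
\end{align*}
Summing over $J$ and using \eqref{sums},
\[
\delta^{-\beta}|L^n\varphi(\sigma_1,u)-L^n\varphi(\sigma_2,u)|\le\big(Cne^{3\eta n-\beta\chi n/2}+Cne^{-\kappa n+5\beta\Lambda n}+C_n\delta^\beta\big)\|\varphi\| .
\]
Since $3\eta=0.3\beta\chi$ and $5\beta\Lambda\le\kappa/4$, this proves \eqref{LY}.
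\end{proof}

\begin{lemma}\label{lem:radius}
The spectral radius of $L$ is $1$. Every bounded curve satisfies the first hypothesis of Lemma \ref{lem:jensen}.
\end{lemma}

\begin{proof}
Let $F$ be Lipschitz and put $L_t=e^{tF}L$. The essential spectral radius is upper semicontinuous, so for small $t\ge0$ that of $L_t$ is less than $e^{P(G+tF)}$. Suppose that the spectral radius $R$ of $L_t$ exceeds $e^{P(G+tF)}$. Then $R^{-n}L_t^n$ is, up to an exponentially small error, a finite sum of terms $n^j\omega^nA_{\omega,j}$ with $|\omega|=1$ and $A_{\omega,j}\ne0$.

By Lemma \ref{lem:B} there are $\varphi\in\cD$, a smooth arc $W$ and a function $u$ for which some $A_{\omega,j}\varphi(W,u)$ is nonzero. A nontrivial linear combination of the sequences $n^j\omega^n$ does not tend to zero. So $|L_t^n\varphi(W,u)|\ge cR^n$ infinitely often. But $|L_t^n\varphi(W,u)|$ is at most a constant multiple of $Z_n^{G+tF}(W)$, which contradicts Proposition \ref{prop:growth}.

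Thus $R\le e^{P(G+tF)}$. This gives the second assertion, since $Z_n^{G+tF}(\sigma)=L_t^n\one(\sigma)$. By (H1) and Ruelle's inequality, an ergodic equilibrium state has one positive and one negative exponent. So Theorem \ref{thm:A} provides an arc with $\frac1n\log Z_n\to0$, and the spectral radius of $L$ is exactly $1$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

Part 1 follows at once from \eqref{Ln}, Proposition \ref{prop:qc} and Lemma \ref{lem:radius}. For the other parts we shall show that, under (H2), the only spectrum of $L$ on the unit circle is a simple eigenvalue at $1$.

Put $\cL=L^q$, and let $d+1$ be the largest size of a Jordan block of $\cL$ on the unit circle. Then for some $\theta<1$,
\begin{equation}\label{expand}
\cL^k=\sum_\omega\sum_{j=0}^dk^j\omega^kA_{\omega,j}+O(\theta^k),
\end{equation}
where $\omega$ runs over a finite subset of the unit circle and some $A_{\omega,d}$ is nonzero. Define
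\[
\varphi_0=\lim_{N\to\infty}\frac1N\sum_{k=1}^Nk^{-d}\cL^k\one .
\]
Then $\varphi_0\ge0$ and $\cL\varphi_0=\varphi_0$. Each $\varphi\in\cD$ is bounded pointwise by $C_\varphi\one$ for some constant $C_\varphi$. Averaging $k^{-d}\omega^{-k}\cL^k\varphi$ gives
\begin{equation}\label{dom}
|A_{\omega,d}\varphi(\sigma,u)|\le C_\varphi\,\varphi_0(\sigma,u)\qquad(u\ge0).
\end{equation}
In particular $\varphi_0\ne0$.

For a sequence $(x_n)_{n\in q\mathbb N}$, let $\uM(x_n)$ and $\lM(x_n)$ be the upper and lower limits of $\frac1N\sum_{k=1}^Nk^{-d}x_{kq}$. For fixed $m\in q\mathbb N$, both means of $Z_{n+m}(\sigma)$ equal $\varphi_0(\sigma)$.

We say that a bounded curve has \emph{full growth} if $\limsup\frac1n\log Z_n(\sigma)=0$. If it does not, the main terms in \eqref{expand} contribute nothing to $Z_{kq}(\sigma)$. So $Z_{kq}(\sigma)\le C\theta^k$, uniformly over such curves.

\subsection{A compact family of curves}

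\begin{lemma}\label{lem:tight}
There are $c>0$ and a $C^1$-compact set $\cK$ of bounded curves of full growth such that, for every bounded curve $\sigma$,
\[
\lM\Big(\sum_{I\in\cI_n(\sigma):\ \sigma_I\in\cK}\underline w_I\Big)\ge c\,\varphi_0(\sigma).
\]
\end{lemma}

\begin{proof}
Let $n\ge m_0$ be multiples of $q$. Call $I\in\cI_n(\sigma)$ \emph{regular} if, for every multiple $m$ of $q$ with $m_0\le m\le n$, it is good when regarded as a descendant of the curve containing it at time $n-m$. By Proposition \ref{prop:count}, the other intervals have total weight at most
\[
E_n=C\sum_{m_0\le m\le n}e^{-\kappa m}T_{n-m}(\sigma).
\]

A regular $I$ has a long ancestor $I'$ at a time in $(n-m_0,n]$, by (G1). For each multiple $m\ge m_0$ of $q$, the speed of $f^{n-m}\sigma$ is constant on $I'$ up to a factor $1.1$. So (G2) shows that $f^{n-m}\sigma(I')$ has length at most $C(m_0)e^{-0.9\chi m}$. As $G$ is H\"older, $S_nG$ varies by at most $C(m_0)$ on $\sigma(I')$. Also $f^n\sigma(I')$ has length at least $e^{-m_0\Lambda}\epsilon/2$. Therefore
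\begin{equation}\label{reg}
w_I\le C(m_0)\,\underline w_I\qquad\text{and}\qquad w_I\le C(m_0)\,Z_n(\sigma|I').
\end{equation}
Each $I'$ has a number of descendants at time $n$ bounded in terms of $m_0$, and almost every point lies in at most $m_0$ of the intervals $I'$. It follows that $T_n(\sigma)\le C(m_0)Z_n(\sigma)+E_n$.

Choose $m_0$ so that the coefficients in $E_n$ sum to at most $1/2$. Since $Z_n=O(n^d)$, induction gives $T_n=O(n^d)$. We then have $\uM(T_n)\le C(m_0)\varphi_0(\sigma)+\frac12\uM(T_n)$. So there is $C_1$, independent of $\sigma$, with
\[
\uM(T_n(\sigma))\le C_1\varphi_0(\sigma).
\]

Choose $m_1\in q\mathbb N$ such that $Z_{m_1}<1/(4C_1)$ on all bounded curves without full growth. Let $\cK$ be the set of bounded curves with $Z_{m_1}\ge1/(4C_1)$. Their speeds are bounded below, so $\cK$ is compact by the Arzel\`a--Ascoli theorem. Let $C_2$ be the supremum of $Z_{m_1}$ over bounded curves. For any choice of $m_0$, \eqref{reg} gives
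\[
Z_{n+m_1}(\sigma)\le\sum_Iw_IZ_{m_1}(\sigma_I)\le\frac{T_n(\sigma)}{4C_1}+C_2E_n+C_2C(m_0)\sum_{\sigma_I\in\cK}\underline w_I .
\]
Now $\uM(E_n)\le Ce^{-\kappa m_0}C_1\varphi_0(\sigma)$. Take $m_0$ so large that $C_2\uM(E_n)\le\varphi_0(\sigma)/4$ for all $\sigma$, and pass to means.
\end{proof}

\subsection{Crossing a stable manifold}

Assume (H2) from now on. The measure $\mu_G$ is hyperbolic. By Katok's theorem \cite{Ka}, in the form given in \cite[Theorems 1 and 2]{BCS1}, there is a periodic saddle orbit $\mathcal O$ such that for $\mu_G$-almost every $x$, the curve $W^u(x)$ meets $W^s(\mathcal O)$ transversally and $W^s(x)$ meets $W^u(\mathcal O)$ transversally.

\begin{lemma}\label{lem:cross}
Let $p\in\mathcal O$. For $\mu_G$-almost every $x$, every neighbourhood of $x$ in $W^u(x)$ crosses $W^s(p)$. Every bounded curve of full growth crosses $W^s(p)$.
\end{lemma}

\begin{proof}
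Since $f$ permutes the stable manifolds of the points of $\mathcal O$, the curve $W^u(y)$ crosses $W^s(p)$ for a set of $y$ of positive measure. On a subset $A$ of positive measure, $y$ is joined in $W^u(y)$ to a crossing by an arc whose backward iterates shrink exponentially, with uniform constants. If $\pi$ is the period of $p$, then $\mu_G$ is ergodic for $f^\pi$. So almost every $x$ visits $A$ infinitely often under $f^\pi$. Pulling back the crossings proves the first assertion.

Let $\sigma$ have full growth, and choose $n_i\in q\mathbb N$ with $\frac1{n_i}\log Z_{n_i}(\sigma)\to0$. By Lemmas \ref{lem:jensen} and \ref{lem:radius}, the measures $\mu_{n_i}$ associated with $\sigma$ converge to $\mu_G$. The bad intervals of $\cI_{n_i}(\sigma)$ have $\lambda_{n_i}$-measure at most $Ce^{-\kappa n_i}/Z_{n_i}(\sigma)$, which tends to $0$. Let $X_j$ be the closure of the union of all long curves $\sigma_I$ at times at least $j$. By (G1), $\liminf_i\mu_{n_i}(X_j)\ge\rho/q$. Hence $\mu_G(\bigcap_jX_j)\ge\rho/q$.

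Take an Oseledets regular $x\in\bigcap_jX_j$ which satisfies the first assertion for all points of $\mathcal O$. There are long curves, at times $j_i\to\infty$, containing points which converge to $x$. Together with its two neighbours, each of them forms a straight arc $\Gamma_i\subset f^{j_i}\sigma$ with speed between $3\epsilon/2$ and $3\epsilon$. After passing to a subsequence, $\Gamma_i$ converges in $C^1$ to an arc $\Gamma$ with $x$ in its interior.

For $m\in q\mathbb N$ with $q\le m\le j_i$, the arc $f^{-m}\Gamma_i$ is a restriction of a bounded curve. So $f^{-m}\Gamma$ is a bounded curve for all such $m$. The tangent vector of $\Gamma$ at $x$ thus has bounded backward iterates. It therefore lies in $E^u(x)$, and its backward iterates decay exponentially. By \eqref{chord}, so do the lengths of $f^{-m}\Gamma$. Hence $\Gamma$ is a neighbourhood of $x$ in $W^u(x)$, and it crosses the stable manifold of every point of $\mathcal O$. The same is then true of $\Gamma_i$ for large $i$, and so of $\sigma$.
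\end{proof}

Fix $p\in\mathcal O$. The next step uses time reversal.

\begin{lemma}\label{lem:crofton}
There is a compact arc $W_0\subset W^u(p)$ with $\varphi_0(W_0)>0$.
\end{lemma}

\begin{proof}
Everything proved so far applies to $f^{-1}$ and $G\circ f^{-1}$, with the same $r$, $q$ and $\epsilon$. Mark the corresponding objects with a minus sign. By Lemma \ref{lem:cross}, every curve in $\cK^-$ crosses $W^u(p)$. By compactness there is a compact arc $W_0\subset W^u(p)$ which they all cross.

Since $\varphi_0^-\ne0$, Lemma \ref{lem:B} gives a smooth family of bounded curves $\tau_s$, $0\le s\le s_0$, which foliate a small rectangle and satisfy $\varphi_0^-(\tau_s)>0$. The coordinate $s$ is a Lipschitz function on this rectangle. The area formula on $f^nW_0$ therefore gives
\[
Z_n(W_0)\ge c\int_0^{s_0}\sum_{y\in W_0\cap f^{-n}\tau_s}e^{S_nG(y)}\,ds .
\]
Each $I\in\cI_n^-(\tau_s)$ whose curve lies in $\cK^-$ contributes a point $y$ to the sum, and different intervals contribute different points. The corresponding term is at least $\underline w^-_I$, because $S_nG(y)=\sum_{j=1}^nG(f^{-j}z)$ for $z=f^ny$. By Fatou's lemma and Lemma \ref{lem:tight} for $f^{-1}$,
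\[
\liminf_{N\to\infty}\frac1N\sum_{k=1}^Nk^{-d^-}Z_{kq}(W_0)>0 .
\]
This forces $d\ge d^-$. By symmetry $d=d^-$, and the limit above is $\varphi_0(W_0)$.
\end{proof}

We shall use the inclination lemma \cite[\S6.2]{KH}. If an arc $\sigma$ crosses $W^s(p)$ and $n\to\infty$ along multiples of the period, then $f^n\sigma$ contains arcs converging to $W_0$ in $C^1$. These arcs can be taken bounded in $C^{r-1,1}$, as Lemma \ref{lem:B} requires. Indeed, near $p$ they are graphs over the local unstable manifold. For $2\le j\le r$ the graph transform multiplies the supremum of the $j$th derivative by a factor less than one, up to a term controlled by the lower derivatives. If $\sigma$ crosses the stable manifolds of all points of $\mathcal O$, the conclusion holds as $n\to\infty$ through all integers.

\subsection{The spectral gap}

\begin{lemma}\label{lem:doeblin}
Let $\Omega\subset\cB$ be a compact set of nonnegative elements on which $\cL$ acts as a minimal homeomorphism. Suppose that $\psi_*(W_0)>0$ for some $\psi_*\in\Omega$. Then $d=0$, and there is $c>0$ such that $\psi\ge c\varphi_0$ for all $\psi\in\Omega$.
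\end{lemma}

\begin{proof}
Let $\psi\in\Omega$ and $\sigma\in\cK$. Choose $k_i\to\infty$ such that $\psi_i=\cL^{-k_i}\psi$ converges to $\psi_*$, the inverse being taken in $\Omega$. By Lemma \ref{lem:cross} and the inclination lemma, $f^{k_iq}\sigma$ contains arcs $W_i$ with $\psi_i(W_i)\to\psi_*(W_0)$. Since $\psi(\sigma)=\cL^{k_i}\psi_i(\sigma)$ and $\psi_i\ge0$, we get $\psi(\sigma)>0$. By compactness, $\psi(\sigma)\ge c_1>0$ on $\Omega\times\cK$.

Now let $\sigma$ be any bounded curve. Writing $\psi=\cL^k(\cL^{-k}\psi)$, we find
\[
\psi(\sigma)\ge c_1\sum_{I\in\cI_{kq}(\sigma):\ \sigma_I\in\cK}\underline w_I\qquad(k\ge1).
\]
Lemma \ref{lem:tight} gives $\psi(\sigma)\lM(1)\ge c\varphi_0(\sigma)$. If $d>0$ then $\lM(1)=0$, contradicting $\varphi_0\ne0$. So $d=0$, and $\psi(\sigma)\ge c\varphi_0(\sigma)$ for all bounded curves. Cutting a curve into short pieces and using positivity, we obtain $\psi(\sigma,u)\ge c\varphi_0(\sigma,u)$ for all $u\ge0$.
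\end{proof}

Taking $\Omega=\{\varphi_0\}$ shows that $d=0$. Let $\Pi=\sum_\omega A_{\omega,0}$ be the spectral projection for the unit circle. Take a real $\varphi\in\cD$, and let $\Omega$ be the closure of the orbit of $\Pi\varphi$ under $\cL$. On the range of $\Pi$, the operator $\cL$ is diagonalizable with eigenvalues of modulus one. So $\Omega$ is compact and minimal. Its elements are real, and by \eqref{dom} they lie between two fixed multiples of $\varphi_0$.

Let $t_-$ be the largest number, and $t_+$ the smallest, such that $t_-\varphi_0\le\psi\le t_+\varphi_0$ for all $\psi\in\Omega$. Apply Lemma \ref{lem:doeblin} to the sets $\Omega-t_-\varphi_0$ and $t_+\varphi_0-\Omega$. Its conclusion would contradict the extremality of $t_\pm$. Hence, for every $\psi\in\Omega$,
\[
t_-\varphi_0(W_0)=\psi(W_0)=t_+\varphi_0(W_0).
\]
Since $\varphi_0(W_0)>0$, we get $t_-=t_+$. So $\Pi\varphi$ is a multiple of $\varphi_0$, and by density $\Pi$ has rank one. Then $\varphi_0$ is also an eigenvector of $L$, and its eigenvalue is $1$ by positivity. We conclude that, for some $\theta<1$ and some $\ell\in\cB^*$ with $\ell(\one)=1$,
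\begin{equation}\label{sg}
L^n=\Pi+R_n,\qquad\Pi\varphi=\ell(\varphi)\varphi_0,\qquad\|R_n\|\le C\theta^n\qquad(n\ge0).
\end{equation}

\subsection{The end of the proof}

By \eqref{Ln} and \eqref{sg}, $Z_n(W)=c(W)+O(\theta^n)$ with $c(W)=\varphi_0(W)$. If $c(W)>0$, some bounded curve in $W$ has full growth, and it crosses $W^s(p)$ by Lemma \ref{lem:cross}. Conversely, suppose that $W$ crosses $W^s(p)$. By the inclination lemma and Lemma \ref{lem:crofton}, $\varphi_0$ is positive on some iterate of $W$, and hence on $W$. Together with the first assertion of Lemma \ref{lem:cross}, this proves part 2.

For part 3, the definitions give
\[
Z_n(W)\int F\,d(f^k_*\lambda_n)=\big(L^k(F\,L^{n-k}\one)\big)(W).
\]
By \eqref{sg} and Lemma \ref{lem:B}, the right side equals
\begin{equation}\label{four}
c(W)\,\ell(F\varphi_0)+\big(R_k(F\varphi_0)\big)(W)+c(W)\,\ell(F\,R_{n-k}\one)+O(\|F\|_\alpha\theta^n).
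\end{equation}
Dividing by $Z_n(W)$ gives \eqref{rate}, with $\ell(F\varphi_0)$ in place of $\int F\,d\mu_G$. Summing over $0\le k<n$ gives
\[
\int F\,d\mu_n=\ell(F\varphi_0)+\frac{B_W(F)}n+O(\theta^n),
\]
where
\[
B_W(F)=\frac1{c(W)}\sum_{k\ge0}\big(R_k(F\varphi_0)\big)(W)+\sum_{k\ge1}\ell(F\,R_k\one).
\]
Finally, $\mu_n\to\mu_G$ by Proposition \ref{prop:growth} and Lemma \ref{lem:jensen}. So $\ell(F\varphi_0)=\int F\,d\mu_G$, and the proof is complete. \qed

\begin{remark}\label{rem:sharp}
Taking $k=0$ and $k=n$ in \eqref{four} shows that $\lambda_n$ converges to a probability measure $\lambda_\infty$ on $W$, and that $f^n_*\lambda_n$ converges to the probability measure $\nu:F\mapsto\ell(F\one)$, which does not depend on $W$. By telescoping,
\[
B_W(F-F\circ f)=\int F\,d\lambda_\infty-\int F\,d\nu .
\]
Thus $B_W\ne0$ unless $\nu$ is carried by $W$. In particular, $B_W\neq0$ for at least one of any two disjoint arcs crossing $W^s(p)$.
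\end{remark}

\section{Generalizations and questions}

We end with the directions in which our results are incomplete.

\begin{enumerate}
\item Example \ref{ex:high} shows that (H1) and (H2) do not imply \eqref{rate} in higher dimensions. A natural additional hypothesis is a weighted form of Buzzi's entropy-hyperbolicity \cite{Bz}: for some $k$, discs of dimension less than $k$ have pressure less than $P(G)$ under $f$, and discs of dimension less than $\dim M-k$ have the same property under $f^{-1}$. We have not proved Theorem \ref{thm:B} under this hypothesis. The subdivision and matching in \S4 use that curves are one-dimensional.

\item Theorem \ref{thm:PP} needs only $C^{1+\alpha}$ regularity, while our theorems are for $C^\infty$ maps. In view of \cite{Z}, one may ask whether Theorem \ref{thm:B} holds, for $G=0$, for $C^r$ diffeomorphisms with entropy greater than $\frac1r\lim\frac1n\log\max\|Df^{\pm n}\|$. Our estimates do not reach this threshold.

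\item There is a version of Theorem \ref{thm:PP} for hyperbolic attracting flows \cite{PP1}. An exponential rate for three-dimensional flows would also require cancellation in the flow direction, which our argument does not provide.
\end{enumerate}

\end{document}
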